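\documentclass[reqno,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremroman}{Theorem}
\renewcommand{\thetheoremroman}{\Roman{theoremroman}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\spt}{spt}

\title[Geodesic motion for Gross-Pitaevskii equations]{Geodesic motion of solitary waves and vortex rings for Gross-Pitaevskii equations on Riemannian manifolds}
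\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that ground state traveling waves of the Gross-Pitaevskii equation, placed at a small scale on a closed Riemannian manifold, persist and move along geodesics. The result holds in every dimension $N\ge2$ for every momentum above the existence threshold. In dimension $N\ge3$ it also holds for vortex rings of every size between the core size and the size of the manifold. Several waves move independently until they collide. No uniqueness or nondegeneracy of the waves is needed. The proof combines a sharp isoperimetric-type inequality between energy and momentum with deformations of the metric along an approximate Killing field.
\end{abstract}

\maketitle

\section{Introduction and Main Result}

Let $(M,g)$ be a smooth closed oriented Riemannian manifold of dimension $N\ge2$. We study the time-dependent \emph{Gross-Pitaevskii} equation
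\begin{equation}\label{eq:GP}\tag{GP}
i\kappa\,\Psi_t+\Delta\Psi=\frac1{\eps^2}\nabla W(\Psi),\qquad \Psi\colon M\times\R\to\C .
\end{equation}
Here $\eps>0$ is the core size, $\kappa>0$ fixes the unit of time, and the model potential is $W(u)=\frac14(1-|u|^2)^2$.

In $\R^N$ this equation has a family of localized traveling waves, found numerically by Jones and Roberts \cite{JR}. The slow ones are vortex pairs or vortex rings and the fast ones are vortex-free pulses. For their existence see \cite{BOS,BGS,Maris,CM,GLQW}. On a closed manifold, Corona, Nardulli, Oliver-Bonafoux and Orlandi \cite{CNOO} obtained solutions carrying a small vortex ring for the time-independent equation with a drift $X$. As they observe, these are traveling waves of \eqref{eq:GP} when $X$ is a Killing field. Most metrics have no Killing field, and one would like to know what becomes of the traveling waves in that case. We show that they persist on every manifold and follow its geodesics.

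We make the following assumption, which the model potential satisfies for $N\le3$.
\begin{enumerate}[label=(W)]
\item\label{ass:W} $W$ is radial, of class $C^2$, and equal to $\frac14(1-|u|^2)^2$ for $|u|\le2$. There is $\ell\ge2$ with $(N-2)\ell<2N$ such that $W(u)\ge c|u|^\ell$ and $|D^2W(u)|\le C|u|^{\ell-2}$ for $|u|\ge2$.
\end{enumerate}
By a \emph{solution} we mean $\Psi\in C(\R;H^2)\cap C^1(\R;L^2)$. Every datum in $H^2$ generates one for the model potential when $N\le3$ \cite{BGT}, and in any dimension when $\ell=2$, since $\nabla W$ is then globally Lipschitz \cite{Caz}.

Set $e_\eps(u)=\frac12|\nabla u|^2+\eps^{-2}W(u)$ and $j(u)=u^1\dd u^2-u^2\dd u^1$. Given sequences $\eps_k,\kappa_k,a_k>0$, the normalized \emph{energy measure} of $u$ and its \emph{momentum} along a vector field $\xi$ are
\begin{equation}\label{eq:muP}
\mu_k(u)\coloneqq\frac1{a_k}\,e_{\eps_k}(u)\,\dd v_g,\qquad
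P_k(u;\xi)\coloneqq\frac{\kappa_k}{2a_k}\int_Mj(u)(\xi)\,\dd v_g .
\end{equation}
We consider two regimes. Each comes with a concave \emph{dispersion curve} $\E$ and a threshold $p_0$.
\begin{itemize}
\item[(S)] \emph{Solitary waves.} Here $N\ge2$, $\eps_k\to0$, $\kappa_k=1/\eps_k$ and $a_k=\eps_k^{N-2}$. The number $\E(p)$ is the least energy at momentum $p$ in $\R^N$, for $\eps=1$, and $p_0=\inf\{p:\E(p)<\sqrt2\,p\}$. For $p>p_0$ this minimum is attained by traveling waves, called \emph{ground states} (see Theorem~\ref{thm:CM}).
\item[(R)] \emph{Vortex rings of size $r_k$.} Here $N\ge3$, $r_k\to0$ and $\eps_k/r_k\to0$. With $L_k=\log(r_k/\eps_k)$ we take $\kappa_k=L_k/r_k$ and $a_k=\pi L_kr_k^{N-2}$. The number $\E(p)=c_Np^{\frac{N-2}{N-1}}$ is the area of the boundary of a flat $(N-1)$-disk of volume $p$, and $p_0=0$.
\end{itemize}
Let $x_1,\dots,x_n\in M$ be distinct, let $\nu_i\in T_{x_i}M$ be unit vectors and let $p_i>p_0$. We say that a sequence $(u_k)$ \emph{concentrates at} $(x_i,\nu_i,p_i)_{i\le n}$ if
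\begin{equation}\label{eq:conc}
\mu_k(u_k)\rightharpoonup\sum_{i=1}^n\E(p_i)\,\delta_{x_i},\qquad
P_k(u_k;\xi)\to\sum_{i=1}^np_i\,g(\nu_i,\xi(x_i))
\end{equation}
for every smooth co-exact field $\xi$, that is, whenever $\iota_\xi\dd v_g$ is exact. We write $\E'_+\le\E'_-$ for the right and left derivatives of $\E$.

\begin{theoremroman}[Main result]\label{thm:main}
Assume \ref{ass:W} and one of the regimes \textup{(S)}, \textup{(R)}. Let $\Psi_k$ be solutions of \eqref{eq:GP} whose initial data concentrate at $(x_i,\nu_i,p_i)_{i\le n}$, and let $\gamma_i(s)=\exp_{x_i}(s\nu_i)$. Along a subsequence there exist $T\in(0,\infty]$ and Lipschitz functions $s_i\colon[0,T)\to\R$, with
\[
s_i(0)=0,\qquad \E'_+(p_i)\le s_i'(t)\le\E'_-(p_i)\quad\text{for a.e. }t,
\]
such that the following hold.
\begin{enumerate}[label=\textup{\roman*)}]
\item If $t_k\to t$ in $[0,T)$, then $\Psi_k(t_k)$ concentrates at $\big(\gamma_i(s_i(t)),\dot\gamma_i(s_i(t)),p_i\big)_{i\le n}$.
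\item Either $T=\infty$, or two of the points $\gamma_i(s_i(t))$ meet as $t\uparrow T$. In particular $T=\infty$ if $n=1$.
\item Let $t_k\to t$ in $[0,T)$, fix $i$, and use normal coordinates at $\gamma_i(s_i(t))$. Along a further subsequence there are points $y_k\to0$ with the following property. In regime \textup{(S)}, $\Psi_k(y_k+\eps_k\,\cdot\,,t_k)$ converges in $H^1_{\rm loc}(\R^N)$ to a ground state of momentum $p_i$ in the direction $\dot\gamma_i(s_i(t))$. In regime \textup{(R)}, the Jacobians of $\Psi_k(y_k+r_k\,\cdot\,,t_k)$ converge to $\pi$ times the boundary of a flat disk of volume $p_i$ orthogonal to $\dot\gamma_i(s_i(t))$.
\end{enumerate}
\end{theoremroman}

\begin{remark}[The speed]
The function $\E$ is differentiable everywhere in regime (R), and outside a countable set in regime (S). If it is differentiable at each $p_i$, then $s_i(t)=\E'(p_i)t$ and the whole sequence converges in i).
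\end{remark}

\begin{remark}[Initial data]
Data satisfying \eqref{eq:conc} exist for any choice of the parameters. In regime (S), cut off a ground state far from its center as in \eqref{eq:cut}, rescale it, and transplant it by normal coordinates. In regime (R), transplant the standard vortex ring of \cite{BOS}, as in \cite[Section 6]{CNOO}. For $n\ge2$ take a product. Thus every geodesic is the limit trajectory of a solitary wave.
\end{remark}

\begin{remark}[Comparison with \cite{CNOO}]
The setting of \cite{CNOO}, a small flux $\phi$ followed by $\eps\to0$, is the part of regime (R) where $\phi=p\,r^{N-1}$ and $\eps$ is very small in terms of $r$. Theorem~\ref{thm:main} needs only $\eps\ll r\ll1$. It also shows that if traveling waves moving with a Killing field $X$ concentrate at $x$, then the orbit of $X$ through $x$ is a geodesic. Equivalently, $x$ is a critical point of $|X|$.
\end{remark}

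\begin{remark}[What is not covered]
We obtain no rate of convergence and no information after a collision. We do not treat trapping potentials, a non-Killing drift, or vortex pairs on surfaces whose separation is much larger than $\eps$.
\end{remark}

We now compare with earlier work. Kimura \cite{Kim} conjectured that a tight pair of point vortices on a surface follows a geodesic. For this system of ordinary differential equations see \cite{BK,BP}, and see \cite{CS} for its derivation from \eqref{eq:GP}. Theorem~\ref{thm:main} is a version of that principle for the partial differential equation, in all dimensions and including waves without vortices.

In Euclidean space, Jerrard \cite{Jer02} proved that round vortex spheres translate, by combining the conservation of momentum with the isoperimetric inequality. Del Pino, Juneman, Musso and Wei \cite{DJMW} recently constructed solutions that follow a given smooth binormal flow on a compact time interval. In regime (R) a ring travels a distance that is infinitely large compared with its radius, so a result on such intervals does not apply. For solitons that vanish at infinity, motion in a potential or along geodesics was established in \cite{BJ,FGJS,Stu}. Those proofs use the coercivity of the linearized energy. For Gross-Pitaevskii ground states of general momentum, neither this nor uniqueness is known to us; see \cite{CP} for the planar case with large momentum. To our knowledge, no law of motion in curved space had been proved for these waves.

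Several ideas below are borrowed. Approximate Killing fields along a curve appear in the theorem of Geroch and Jang \cite{GJ}, where the body is assumed to remain concentrated. Gr\"onwall arguments for the difference between an energy and a linear functional of the vorticity or momentum appear in \cite{BJ,JS}. Section~\ref{sec:S} is a concentration-compactness argument in the manner of \cite{Maris,CM}, and the appendix uses the grid method of \cite{ABO}. The step that we believe to be new is Lemma~\ref{lem:deficit}. It bounds the force on the wave linearly by its energy excess, through a deformation of the metric, and replaces the spectral analysis.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects the results that we quote. Section~\ref{sec:outline} states the momentum inequality and outlines the argument, and Section~\ref{sec:functional} records the conservation laws. The momentum inequality is proved in Section~\ref{sec:S} for solitary waves and in Appendix~\ref{app:R} for vortex rings. Section~\ref{sec:killing} constructs the test fields and estimates the force. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

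\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Ground states in Euclidean space}
For $U\colon\R^N\to\C$ let $E(U)=\int e_1(U)$. If $U$ is constant outside a ball, its momentum is the vector $\pp(U)=\frac12\int j(U)$. For general $U$ of finite energy, the first component of $j(U)$ is the sum of an integrable function and of $\partial_1\theta$ for some $\theta\in\dot H^1$. Then $\pp_1(U)$ is half the integral of the integrable part. In regime (S) we set $\E(p)=\inf\{E(U):\pp_1(U)=p\}$.

\begin{theorem}[Chiron and Mari\c s {\cite[Theorem 1.1]{CM}}]\label{thm:CM}
The function $\E$ is concave, increasing and unbounded, with $\E(0)=0$ and $\E'_+(0)=\sqrt2$. Let $p>p_0$, and suppose $\pp_1(U_k)\to p$ and $E(U_k)\to\E(p)$. Then, up to translations and a subsequence, $\nabla U_k\to\nabla U$ and $|U_k|-|U|\to0$ in $L^2$, where $U$ is a minimizer. Every minimizer is the profile of a traveling wave with speed in $[\E'_+(p),\E'_-(p)]$.
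\end{theorem}

One has $p_0=0$ for $N=2$ and $p_0>0$ for $N\ge3$.

\subsection{Currents and Jacobians}\label{sec:gmt}
This subsection is used only in the appendix. We refer to \cite{Simon} for slicing and compactness of integral currents, and write $\M$ for the mass. The Jacobian $J(u)=\frac12\dd j(u)$ is identified with the $(N-2)$-current $Z\mapsto\int J(u)\wedge Z$. We use four results.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} \cite[Theorem 1.1]{ABO}. Let $\Omega\subset\R^N$ be a bounded Lipschitz domain, and suppose $\int_\Omega e_\eps(u_\eps)\le C|\log\eps|$ as $\eps\to0$. Along a subsequence, $J(u_\eps)/\pi$ converges to an integer rectifiable cycle $\Gamma$ in $\Omega$, and $\pi\M(\Gamma)\le\liminf|\log\eps|^{-1}\int_\Omega e_\eps(u_\eps)$.
\item\label{G2} \cite{Alm}. A compactly supported integral $l$-cycle $\Gamma$ in $\R^N$, $l\ge1$, bounds an integral current of mass at most $C_l\M(\Gamma)^{(l+1)/l}$, where $C_l$ is the constant for round $l$-spheres. By projection, this current may be taken in any closed convex set containing $\spt\Gamma$.
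\item\label{G3} \cite{BDF}. If a sequence of such cycles has masses tending to the area of a round $l$-sphere and least filling masses tending to the volume of its flat disk, then their filling distance from congruent copies of that sphere tends to zero.
\item\label{G4} \cite{Jer99,San}, see also \cite[Section 3]{ABO}. Let $f$ be a square of side $\delta$, and suppose $|u|\ge\frac12$ on $\partial f$, with degree $d\ne0$. Then $|d|\big(\log\frac{\delta}{|d|\eps}-C\big)\le C\big(\int_fe_\eps(u)+\delta\int_{\partial f}e_\eps(u)\big)$.
\end{enumerate}

\subsection{Our setting}
In either regime, put
\[
\Pi\coloneqq\E^{-1},\qquad q(m)\coloneqq\Pi(m)/m,\qquad q(0)\coloneqq\Pi'_+(0).
\]
The function $\Pi$ is convex, increasing and locally Lipschitz, and $q$ is continuous and nondecreasing. We have $q(0)=1/\sqrt2$ in regime (S) and $q(0)=0$ in regime (R). For $p>p_0$,
\begin{equation}\label{eq:strict}
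q(m)<q(\E(p))\qquad\text{whenever }0\le m<\E(p).
\end{equation}
Otherwise $\Pi$ would be linear on $[0,\E(p)]$, which would give $p=q(0)\E(p)$.

In regime (S), invariance under isometries gives
\begin{equation}\label{eq:eucl}
|\pp(w)|\le\Pi(E(w))
\end{equation}
for every $w$ of finite energy that is constant outside a ball. In regime (R), the filling mass in \ref{G2} for $l=N-2$ is at most $\Pi(\M(\Gamma))$.

\section{Outline of the proof}\label{sec:outline}

The argument rests on one inequality, which concerns arbitrary maps rather than solutions. By a coordinate ball we mean the image of a Euclidean ball under a chart defined near its closure.

\begin{theorem}[Momentum inequality]\label{thm:ineq}
Let $\xi$ be a smooth divergence-free field with compact support in a coordinate ball $B$. In either regime, if $u_k\in H^1(M,\C)$ and $\mu_k(u_k)\rightharpoonup\mu$, then
\begin{equation}\label{eq:ineq}
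\limsup_{k\to\infty}P_k(u_k;\xi)\le\int_M|\xi(x)|\,q\big(\mu(\{x\})\big)\,\dd\mu(x).
\end{equation}
\end{theorem}

An atom of energy $m$ thus carries momentum at most $\Pi(m)$. Diffuse energy carries at most the momentum of sound waves. In particular,
\begin{equation}\label{eq:simple}
\limsup_{k\to\infty}P_k(u_k;\xi)\le q\big(\mu(\overline B)\big)\int_M|\xi|\,\dd\mu .
\end{equation}
The case of equality determines the shape of the wave.

\begin{proposition}[Profiles]\label{prop:profile}
If $(u_k)$ concentrates at $(x_i,\nu_i,p_i)_{i\le n}$, then the conclusion of Theorem~\ref{thm:main}, part iii), holds for $u_k$ at each $(x_i,\nu_i,p_i)$.
\end{proposition}

To follow one wave, we take a time-independent divergence-free field $\xi$ with $|\xi|\le1$, which is the unit tangent along a piece of the geodesic and whose length decreases quadratically away from it. As long as $P_k(\Psi_k(t);\xi)$ remains close to $p$, inequality \eqref{eq:ineq} is almost an equality. This forces the energy into a single point of the geodesic.

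The time derivative of this momentum is the pairing of the stress tensor with $\nabla\xi$. We need to bound it linearly by the energy excess, since a square root would allow the excess to grow from zero. For this we apply \eqref{eq:simple} to metrics deformed in the direction of the symmetric part of $\nabla\xi$. These metrics have the same volume form as $g$, so the momentum is unchanged, and $\xi$ still has length at most one. The first-order change in the energy is the force that we want to estimate. Gr\"onwall's lemma then closes the argument, and a second deformation of the metric identifies the speed.

\section{Functional setting}\label{sec:functional}

The \emph{stress} of $u$ is the tensor-valued measure
\[
\G_k(u)\coloneqq a_k^{-1}\big(\dd u^1\otimes\dd u^1+\dd u^2\otimes\dd u^2\big)\,\dd v_g .
\]
It is symmetric and nonnegative, with trace at most $2\mu_k(u)$. We write $\langle\cdot,\cdot\rangle$ for the real scalar product of $\C$.

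\begin{lemma}[Conservation laws]\label{lem:cons}
If $\Psi_k$ is a solution, then $\mu_k(\Psi_k(t))(M)$ is constant. For every smooth divergence-free field $\xi$,
\begin{equation}\label{eq:balance}
\frac{\dd}{\dd t}P_k(\Psi_k(t);\xi)=\int_M\nabla\xi:\dd\G_k(\Psi_k(t)).
\end{equation}
\end{lemma}

\begin{proof}
We drop the index. The equation reads $i\kappa\Psi_t=-\Delta\Psi+\eps^{-2}\nabla W(\Psi)$, and pairing it with $\Psi_t$ gives conservation of energy. Since $j(\Psi)(\xi)=\langle i\Psi,\nabla_\xi\Psi\rangle$ and $\operatorname{div}\xi=0$,
\[
\frac\kappa2\frac{\dd}{\dd t}\int_Mj(\Psi)(\xi)=\int_M\langle i\kappa\Psi_t,\nabla_\xi\Psi\rangle
=a\int_M\nabla\xi:\dd\G(\Psi)+\int_M\xi\big(e_\eps(\Psi)\big).
\]
The last integral vanishes.
\end{proof}

\begin{lemma}[Deformations of the metric]\label{lem:metric}
Let $H$ be a smooth field of symmetric trace-free endomorphisms of $TM$, and let $g_\tau=g(e^{\tau H}\cdot,\cdot)$ for $|\tau|\le1$. Suppose that $\mu_k(u_k)\rightharpoonup\mu$, $\G_k(u_k)\rightharpoonup\G$ and $P_k(u_k;\xi)\to P\ge0$, with $\xi$ and $B$ as in Theorem~\ref{thm:ineq}. If $|\xi|_{g_\tau}\le\Lambda$ on $\spt\mu$ for some $\Lambda>0$, then
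\begin{equation}\label{eq:metric}
\E(P/\Lambda)\le\mu(\overline B)-\frac\tau2\int_{\overline B}H:\dd\G+C\tau^2\int_{\overline B}|H|^2\dd\mu ,
\end{equation}
where $C$ depends only on $N$ and $\sup|H|$.
\end{lemma}

\begin{proof}
The metrics $g_\tau$ and $g$ have the same volume form. Hence $\xi$ is divergence-free for $g_\tau$, and neither the momentum nor the potential energy changes. The energy measures for $g_\tau$ converge to $\mu_\tau=\mu+\frac12(e^{-\tau H}-I):\G$. Inequality \eqref{eq:simple} on $(M,g_\tau)$ gives $P\le\Lambda\,\Pi(\mu_\tau(\overline B))$. It remains to expand the exponential.
\end{proof}

\section{The momentum inequality for solitary waves}\label{sec:S}

In this section we are in regime (S). We pass to a subsequence realizing the upper limit in \eqref{eq:ineq}, and fix concentric balls $B'\Subset B''\Subset B$ with $\spt\xi\subset B'$. We dilate the coordinates by $1/\eps_k$. The energy density becomes $e_1(u)$ and the momentum becomes $\frac12\int j(u)(\xi)\,\dd v$, where the coefficients of $g$ and $\xi$ are now functions of $\eps_kx$. Limits of measures are always taken in the original coordinates.

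\begin{lemma}[Smoothing]\label{lem:smooth}
For $h\in(0,1)$ let $v_k$ be the mollification of $u_k$ at scale $h$. On $B''/\eps_k$, for large $k$,
\[
|v_k|+|\nabla v_k|\le C(h),\qquad \|u_k-v_k\|_{L^2}\le Ch,\qquad |P_k(u_k;\xi)-P_k(v_k;\xi)|\le Ch .
\]
Every limit $\mu^h$ of the energy measures of $v_k$ satisfies $\mu^h\le\mu+\lambda_h$, where $\lambda_h$ is a nonnegative measure whose mass tends to zero with $h$.
\end{lemma}

\begin{proof}
The gradients $\nabla u_k$ are bounded in $L^2$. This gives the bound on $\nabla v_k$. By Young's inequality it also gives $\|u_k-v_k\|_{L^2}\le Ch$ and $\|u_k-v_k\|_{L^\ell}\le Ch^{1-N(1/2-1/\ell)}$, where the last exponent is positive. Since $\xi$ is divergence-free, the difference of the momenta is $\frac12\int\langle i(u_k-v_k),\nabla_\xi(u_k+v_k)\rangle=O(h)$.

By \ref{ass:W} and Taylor's formula,
\[
|W(v)-W(u)|\le C\big(W(u)^{\frac12}+W(u)^{1-\frac1\ell}\big)|u-v|+C\big(1+W(u)^{1-\frac2\ell}\big)|u-v|^2+C|u-v|^\ell .
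\]
By H\"older's inequality, $\int|W(v_k)-W(u_k)|$ tends to zero with $h$, uniformly in $k$. By Jensen's inequality, and since the metric varies by $O(\eps_k)$ on unit balls, mollification does not increase the limit of the gradient term. Finally, $v_k$ is bounded because it is Lipschitz and $\int W(v_k)\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq} in regime \textup{(S)}]
Fix $h,\sigma\in(0,\frac12)$. We pass to subsequences freely.

\emph{Step 1: Locating the waves.}
Since $v_k$ is uniformly Lipschitz and $\int W(v_k)\le C$, the set of points of $B'/\eps_k$ where $\big||v_k|-1\big|\ge\sigma$ is covered by a bounded number of unit balls. We merge those that stay at bounded distance. This yields points $z_k^1,\dots,z_k^J$, with mutual distances tending to infinity, such that this set stays at bounded distance from them. We may assume that $\eps_kz^j_k\to x^j$ and that the limits
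\[
m_j\coloneqq\lim_{R\to\infty}\lim_{k\to\infty}\int_{B_R(z_k^j)}e_1(v_k)\,\dd v
\]
exist. Choose $R_k\to\infty$ so slowly that the balls $B_{4R_k}(z_k^j)$ are disjoint, that their energies tend to $m_j$, and that $\eps_kR_k^{N+1}\to0$. The energy in $B_{4R_k}(z_k^j)\setminus B_{R_k/2}(z_k^j)$ then tends to zero.

By the Lipschitz bound, $|v_k|\to1$ uniformly on the annulus $A=B_{2R_k}(z_k^j)\setminus B_{R_k}(z_k^j)$. We can write $v_k=\varrho e^{i\theta}$ on $A$. Indeed, $A$ is simply connected for $N\ge3$. For $N=2$, a nonzero degree would give a positive lower bound for the energy in $A$.

\emph{Step 2: Cutting.}
Let $\bar\theta$ be the mean of $\theta$ on $A$. Let $\chi$ be a cutoff equal to $1$ on $B_{R_k}(z^j_k)$ and to $0$ outside $B_{2R_k}(z^j_k)$, with $|\nabla\chi|\le C/R_k$. On $A$ set
\begin{equation}\label{eq:cut}
w_k^j\coloneqq\big(1+\chi(\varrho-1)\big)\,e^{i(\bar\theta+\chi(\theta-\bar\theta))}.
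\end{equation}
Extend $w^j_k$ by $v_k$ inside $A$ and by $e^{i\bar\theta}$ outside. Define $w_k^0$ on each annulus by the same formula with $1-\chi$ in place of $\chi$. Extend it by $e^{i\bar\theta}$ inside that annulus, and by $v_k$ outside all the balls.

By the Poincar\'e inequality, the energies of $w^j_k$ and $w_k^0$ on $A$ tend to zero. Hence $w_k^j$ has energy $m_j+o(1)$, and the energy measures of $w_k^0$ converge to $\mu^h-\sum_jm_j\delta_{x^j}$.

On $A$, the differentials of the phases of $w_k^j$ and $w_k^0$ add up to $\dd\theta$. Therefore $j(v_k)-j(w_k^j)-j(w_k^0)$ is a sum of three terms of the form $\pm(|w|^2-1)\,\dd\arg w$, and it tends to zero in $L^1(A)$. It follows that
\begin{equation}\label{eq:split}
P_k(v_k;\xi)=P_k(w_k^0;\xi)+\sum_{j=1}^JP_k(w_k^j;\xi)+o(1).
\end{equation}

\emph{Step 3: Estimating the pieces.}
On the ball $B'/\eps_k$ we have $\big||w_k^0|-1\big|\le\sigma$, so $w_k^0=\varrho e^{i\theta}$ with a single-valued phase. Since $\int\xi(\theta)\,\dd v=0$,
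\[
P_k(w_k^0;\xi)=\frac12\int(\varrho^2-1)\,\xi(\theta)\,\dd v
\le\frac{1}{\sqrt2(1-\sigma)}\int|\xi|\Big(\frac{\varrho^2|\nabla\theta|^2}{2}+\frac{(1-\varrho^2)^2}{4}\Big)\dd v .
\]
For $j\ge1$ we freeze the coefficients of $g$ and $\xi$ at $z^j_k$. This changes $P_k(w_k^j;\xi)$ by $O(\eps_kR_k\cdot R_k^{N/2})=o(1)$. Then \eqref{eq:eucl} gives $P_k(w_k^j;\xi)\le|\xi(x^j)|\,\Pi(m_j)+o(1)$. Altogether,
\begin{equation}\label{eq:pieces}
\limsup_{k\to\infty}P_k(u_k;\xi)\le\sum_{j=1}^J|\xi(x^j)|\,m_jq(m_j)+\frac{q(0)}{1-\sigma}\int|\xi|\,\dd\Big(\mu^h-\sum_{j=1}^Jm_j\delta_{x^j}\Big)+Ch .
\end{equation}
Since $m_j\le\mu^h(\{x^j\})$ and $q$ is nondecreasing, the right-hand side is at most
\[
(1-\sigma)^{-1}\int|\xi|\,q(\mu^h(\{x\}))\,\dd\mu^h+Ch .
\]
This integral is nondecreasing in $\mu^h$, and it is Lipschitz for the total variation norm on bounded sets of measures. We conclude by Lemma~\ref{lem:smooth}, letting $h,\sigma\to0$.
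\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:profile} in regime \textup{(S)}]
We drop the index $i$. Let $B$ be a ball in normal coordinates at $x$ whose closure contains no other concentration point. Take $\xi$ with $|\xi|\le1$ and $\xi(x)=\nu$; see Lemma~\ref{lem:fields}.

In \eqref{eq:pieces} the left-hand side is $p=\E(p)q(\E(p))$, and $\mu^h$ has mass at most $\E(p)+o(1)$ as $h\to0$. By \eqref{eq:strict}, the largest $m_j$ tends to $\E(p)$ as $h,\sigma\to0$. The other terms in \eqref{eq:split} are then negligible.

A diagonal choice gives maps $w_k$, constant outside a ball, with $E(w_k)\to\E(p)$ and $\pp(w_k)\cdot\nu\to p$. They satisfy $\|w_k-u_k\|_{L^2(B_{R_k}(z_k))}\to0$, and their energy outside $B_{R_k/2}(z_k)$ tends to zero. By Theorem~\ref{thm:CM}, suitable translates of $w_k$ converge in $H^1_{\rm loc}$ to a map with the same gradient and modulus as a ground state. This limit $U$ has the same energy and momentum, so it is a ground state.

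The centers of these translations lie within $R_k/2+O(1)$ of $z_k$. Hence the same translates of $u_k$ converge to $U$ in $L^2_{\rm loc}$. Since $E(U)=\E(p)=\mu(\{x\})$, no energy is lost, and the convergence holds in $H^1_{\rm loc}$.
\end{proof}

\section{Approximate Killing fields}\label{sec:killing}

Let $\gamma$ be a unit-speed geodesic and let $(s,y)\in\R\times\R^{N-1}$ be Fermi coordinates along it. For small $\rho>0$, depending only on $M$, they are defined for $|s|,|y|\le2\rho$. There the matrix of $g$ equals the identity up to a smooth term vanishing to second order on $\{y=0\}$. Set
\[
B\coloneqq B_g(\gamma(0),4\rho),\qquad
\Omega\coloneqq\{|s|<\rho,\ |y|<2\rho\},\qquad
V\coloneqq\{|s|\le\rho/2,\ |y|\le\rho\}.
\]

\begin{lemma}[Test fields]\label{lem:fields}
There are smooth divergence-free fields $\xi,\hat\xi,\zeta$, compactly supported in $B$, with the following properties. The constants and the $C^1$ norms depend only on $M$ and $\rho$.
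\begin{enumerate}[label=\textup{\roman*)}]
\item $|\xi|\le1$. Equality holds exactly at the points $\gamma(s)$ with $|s|\le\rho$, where $\xi=\dot\gamma(s)$.
\item On $\Omega$ we have $|\nabla\xi|^2+|g(\nabla_\xi\xi,\xi)|\le C(1-|\xi|)$.
\item $|\hat\xi|\le1$, $\spt\hat\xi\subset V$ and $\hat\xi(\gamma(0))=\dot\gamma(0)$.
\item At $\gamma(s)$, for $|s|\le\rho$, we have $\zeta=s\dot\gamma(s)$ and $\nabla\zeta=\operatorname{diag}\big(1,-\frac1{N-1},\dots,-\frac1{N-1}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth radial function $f$, supported in the unit ball of $\R^{N-1}$, with $f(0)=1$, $\int f=0$ and $|f(y)|\le1-c|y|^2$ for $|y|\le1$. The radial field $F$ with $\operatorname{div}F=f$ is smooth and supported in the same ball, and $F(y)=y/(N-1)+O(|y|^3)$. For $b\in(0,\rho)$ and $\chi\in C_c^\infty(-2\rho,2\rho)$, the field
\[
\xi[\chi]\coloneqq\frac{1}{\sqrt{\det g}}\Big(\chi(s)f(y/b)\,\partial_s-\chi'(s)\,bF(y/b)\cdot\partial_y\Big)
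\]
is divergence-free. Choose $0\le\chi_0\le1$, equal to $1$ exactly on $[-\rho,\rho]$, with $|\chi_0'|\le2/\rho$. Put
\[
\xi=\xi[\chi_0],\qquad\hat\xi=\xi[\chi_0(8\,\cdot)],\qquad\zeta=\xi[s\chi_0].
\]
For $|y|\le b$, both $|\xi|^2$ and $|\hat\xi|^2$ are at most
\[
\big(1-c|y|^2/b^2+C|y|^2/\rho^2\big)\big(1+C|y|^2\big).
\]
We fix $b$ so small that this is at most $1-c|y|^2/(2b^2)$. This gives i) and iii).

On $\Omega$ we have $\xi=f(y/b)(\det g)^{-1/2}\partial_s$. The Christoffel symbols and the first derivatives of the coefficient are $O(|y|)$, so $\nabla\xi=O(|y|)$. Moreover $|\xi|^2=f^2g_{ss}/\det g$ has $s$-derivative $O(|y|^2)$, so $g(\nabla_\xi\xi,\xi)=\frac12\xi(|\xi|^2)=O(|y|^2)$. This proves ii). Part iv) follows from the formula for $\zeta$, since the Christoffel symbols vanish on $\gamma$.
\end{proof}

\begin{lemma}[The force is bounded by the energy excess]\label{lem:deficit}
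For $p>p_0$ there are $\eta,C>0$, depending only on $M$, $\rho$, $\E$ and $p$, with the following property. Suppose that
\[
\mu_k(u_k)\rightharpoonup\mu,\quad\G_k(u_k)\rightharpoonup\G,\quad P_k(u_k;\xi)\to P,\quad P_k(u_k;\hat\xi)\to\hat P,
\]
and set $m=\mu(\overline B)$. If $|P-p|+|\hat P-p|+|m-\E(p)|\le\eta$, then
\[
\Big|\int_M\nabla\xi:\dd\G\Big|\le C\big(m-\E(P)\big).
\]
\end{lemma}

\begin{proof}
Put $d=m-\E(P)$. By \eqref{eq:simple} we have $d\ge0$. Since $\Pi$ is locally Lipschitz, $\Pi(m)-P\le Cd$.

\emph{Step 1: Distance from the geodesic.}
Inequality \eqref{eq:simple} reads $P\le\Pi(m)-q(m)\int_{\overline B}(1-|\xi|)\,\dd\mu$. As $q(m)$ is bounded below,
\begin{equation}\label{eq:dist}
\int_{\overline B}(1-|\xi|)\,\dd\mu\le Cd .
\end{equation}

\emph{Step 2: Energy outside $V$.}
Let $m_1=\mu(V)$ and $m_2=m-m_1$. Theorem~\ref{thm:ineq} for $\hat\xi$ gives $\hat P\le\Pi(m_1)$, so $m_2\le C\eta$. For $\xi$ it gives $P\le m_1q(m_1)+m_2q(m_2)$. Since $\Pi(m)\ge mq(m_1)$, we get
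\[
\Pi(m)-P\ge m_2\big(q(m_1)-q(m_2)\big).
\]
For small $\eta$ the bracket is close to $q(\E(p))-q(0)$, which is positive by \eqref{eq:strict}. Hence
\begin{equation}\label{eq:outside}
\mu(\overline B\setminus V)\le Cd .
\end{equation}

\emph{Step 3: Deformation of the metric.}
Take $\varphi\in C_c^\infty(\Omega)$ with $0\le\varphi\le1$ and $\varphi=1$ on $V$. Let $H$ be $\varphi$ times the symmetric part of $\nabla\xi$. It is trace-free because $\operatorname{div}\xi=0$. By Lemma~\ref{lem:fields}, part ii),
\[
|H|^2+|g(H\xi,\xi)|\le C(1-|\xi|).
\]
Therefore
\[
|\xi|_{g_\tau}^2\le|\xi|^2+C|\tau|(1-|\xi|)\le1\qquad\text{for }|\tau|\le\tau_0,
\]
where $\tau_0\in(0,1]$ depends only on $M$ and $\rho$. Lemma~\ref{lem:metric} with $\Lambda=1$ and $\tau=\pm\tau_0$ now yields
\[
\frac{\tau_0}{2}\Big|\int H:\dd\G\Big|\le d+C\int_{\overline B}(1-|\xi|)\,\dd\mu\le Cd ,
\]
where we used \eqref{eq:dist}. Since $\G$ is symmetric, $\int(\nabla\xi-H):\dd\G$ is bounded by $C\mu(\overline B\setminus V)$. The claim follows from \eqref{eq:outside}.
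\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}
Choose $\rho$ so small that the balls $B_i=B_g(x_i,4\rho)$ have disjoint closures. Let $\xi_i,\hat\xi_i,\zeta_i$ and $V_i$ be given by Lemma~\ref{lem:fields} for $\gamma_i$, and put $P_{k,i}(t)=P_k(\Psi_k(t);\xi_i)$. By Lemma~\ref{lem:cons}, the total energy tends to $\sum_i\E(p_i)$ at every time. The momenta along all these fields are therefore Lipschitz in $t$, uniformly in $k$.

\emph{Step 1: The momenta are conserved in the limit.}
Let $t_*>0$ be small and let $t_k\in[0,t_*]$ be arbitrary. Along a subsequence, the energy measures, stresses and momenta of $\Psi_k(t_k)$ converge. Denote their limits by $\mu$, $\G$, $P_i$ and $\hat P_i$, and let $m_i=\mu(\overline{B_i})$.

We have $|P_i-p_i|+|\hat P_i-p_i|\le Ct_*$. Moreover $m_i\ge\E(P_i)$ and $\sum_im_i\le\sum_i\E(p_i)$. Hence $|m_i-\E(p_i)|\le Ct_*$, and
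\[
\sum_i\big(m_i-\E(P_i)\big)\le\sum_i\big(\E(p_i)-\E(P_i)\big)\le C\sum_i|P_i-p_i| .
\]
We fix $t_*$, depending only on $M$, $\rho$, $\E$ and $p_1,\dots,p_n$, so that Lemma~\ref{lem:deficit} applies for each $i$. Since the times $t_k$ were arbitrary, that lemma and \eqref{eq:balance} give
\[
\sum_i|P_{k,i}'(t)|\le C\sum_i|P_{k,i}(t)-p_i|+o(1)\qquad\text{uniformly on }[0,t_*].
\]
As $P_{k,i}(0)\to p_i$, Gr\"onwall's lemma shows that $P_{k,i}\to p_i$ uniformly on $[0,t_*]$.

\emph{Step 2: Concentration.}
For any limit as in Step 1 we now have $P_i=p_i$. Hence $m_i=\E(p_i)$, and $\mu$ vanishes outside the sets $\overline{B_i}$. Theorem~\ref{thm:ineq} gives
\[
\E(p_i)\,q(\E(p_i))=p_i\le\int_{\overline{B_i}}|\xi_i|\,q(\mu(\{x\}))\,\dd\mu .
\]
By \eqref{eq:strict}, the restriction of $\mu$ to $\overline{B_i}$ is a single atom, located at a point where $|\xi_i|=1$. It lies in $V_i$ by \eqref{eq:outside}. So it is a point $\gamma_i(s)$ with $|s|\le\rho/2$.

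Let $\omega$ be a smooth divergence-free field with compact support in $B_i$. Theorem~\ref{thm:ineq} for $\xi_i+\tau\omega$ shows that every limit $P_\omega$ of $P_k(\Psi_k(t_k);\omega)$ satisfies
\[
p_i+\tau P_\omega\le p_i\,|\dot\gamma_i(s)+\tau\omega(\gamma_i(s))|\qquad\text{for all }\tau\in\R .
\]
Differentiating at $\tau=0$, we obtain $P_\omega=p_i\,g(\dot\gamma_i(s),\omega(\gamma_i(s)))$.

For a field supported in a coordinate ball away from the atoms, the momentum tends to zero by Theorem~\ref{thm:ineq}. Every co-exact field is a finite sum of fields of these two kinds, as one sees by applying a partition of unity to a primitive. Thus $\Psi_k(t_k)$ concentrates at points of the geodesics $\gamma_i$, with directions $\dot\gamma_i$ and momenta $p_i$.

The functions $s_{k,i}(t)\coloneqq P_k(\Psi_k(t);\zeta_i)/p_i$ are uniformly Lipschitz. Along a subsequence they converge uniformly on $[0,t_*]$ to functions $s_i$ with $s_i(0)=0$. Taking $\omega=\zeta_i$ above shows that, when $t_k\to t$, the $i$-th atom is $\gamma_i(s_i(t))$. This proves i) on $[0,t_*]$.

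\emph{Step 3: The speed.}
Consider again a limit as in Step 1, and put $A=\int\nabla\zeta_i:\dd\G$. By \eqref{eq:balance}, $A$ is the limit of $p_is_{k,i}'(t_k)$. Apply Lemma~\ref{lem:metric} to the field $\xi_i$, taking for $H$ the symmetric part of $\nabla\zeta_i$. By Lemma~\ref{lem:fields}, part iv), the field $\xi_i$ has $g_\tau$-length $e^{\tau/2}$ at the atom. Therefore
\[
\E(e^{-\tau/2}p_i)\le\E(p_i)-\frac\tau2A+C\tau^2 .
\]
Letting $\tau\downarrow0$ gives $A\le p_i\E'_-(p_i)$, and letting $\tau\uparrow0$ gives $A\ge p_i\E'_+(p_i)$. Since the times $t_k$ were arbitrary, $\E'_+(p_i)-o(1)\le s'_{k,i}\le\E'_-(p_i)+o(1)$ uniformly on $[0,t_*]$. The bounds on $s_i'$ follow.

\emph{Step 4: Continuation.}
The sequence $\Psi_k(t_*)$ satisfies the hypothesis of the theorem, with the same geodesics and the same $p_i$. We repeat the argument and take a diagonal subsequence. Let $T$ be the sum of the time steps. The steps are bounded below as long as the mutual distances of the points $\gamma_i(s_i(t))$ are. Since these points are Lipschitz in $t$, two of them meet as $t\uparrow T$ if $T<\infty$. This proves i) and ii). Part iii) is Proposition~\ref{prop:profile}.
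\end{proof}

\appendix
\section{The momentum inequality for vortex rings}\label{app:R}

We work in regime (R). By approximation we may assume that each $u_k$ is smooth. Fix concentric balls $B'\Subset B''\Subset B$ and a form $Y$, compactly supported in $B'$, with $\dd Y=\iota_\xi\dd v_g$. We dilate the coordinates by $1/r_k$ and write $\hat\eps=\eps_k/r_k$, $L=L_k$ and $e=e_{\hat\eps}(u_k)$. Then $\mu_k(u_k)=(\pi L)^{-1}e\,\dd v$, and by Stokes' theorem
\[
\int_{B/r_k}e\le CL,\qquad P_k(u_k;\xi)=\frac1\pi\int J(u_k)\wedge Y_k .
\]
Here $Y_k$ is the form whose coefficients are those of $Y$, evaluated at $r_kx$ and divided by $r_k$. Thus $|\nabla Y_k|\le C$, but $Y_k$ itself is only $O(1/r_k)$. For this reason \ref{G1} does not suffice, and we first replace the Jacobians by integral cycles.

\begin{lemma}[Polyhedral approximation]\label{lem:poly}
There are compactly supported integral $(N-2)$-cycles $\Gamma_k$ in $\R^N$, with $\M(\Gamma_k)\le C$, such that:
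\begin{enumerate}[label=\textup{\roman*)}]
\item $P_k(u_k;\xi)-\Gamma_k(Y_k)\to0$;
\item for any $z_k\in\Z^N\cap(B'/r_k)$, the translates by $-z_k$ of $\Gamma_k-J(u_k)/\pi$ tend to zero as distributions.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta=L^{-2}$ and $J=J(u_k)$. For $b\in[0,\delta]^N$ consider the cells of the cubical grid with vertices $b+\delta\Z^N$ that lie in $B/r_k$. Let $K_1(b)$ and $K_2(b)$ be its skeleta of dimensions one and two. For every $\varphi\ge0$ and $l=1,2$, the average in $b$ of $\delta^{N-l}\int_{K_l(b)}\varphi$ is at most $C\int\varphi$.

Each edge $\epsilon$ and each $2$-face $f$ has a dual cell $\epsilon^*$, $f^*$, of complementary dimension and with the same center. We orient $f^*$ so that $f\times f^*$ is positive. Let $Z$ be an $(N-2)$-form such that the $1$-neighborhood $\mathcal N(Z)$ of its support lies in $B/r_k$. For any $1$-form $\alpha$, Stokes' theorem gives
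\begin{equation}\label{eq:parts}
\sum_f\int_f\dd\alpha\int_{f^*}Z=\sum_\epsilon\pm\int_\epsilon\alpha\int_{\epsilon^*}\dd Z .
\end{equation}

\emph{Step 1: Choice of the grid.}
Put $I_b(Z)=\sum_f\int_fJ\int_{f^*}Z$. Its average in $b$ is $\int J\wedge Z^\delta$, where $Z^\delta$ is the mean of $Z$ over cubes of side $\delta$. Clearly $|Z^\delta-Z|\le C\delta\|\nabla Z\|_\infty$.

Differentiating $I_b(Z)$ in $b_l$ produces two sums, containing $\partial_lZ$ and $\partial_lJ$ respectively. Since $J$ is closed, $\partial_lJ=\dd(\iota_{\partial_l}J)$, and \eqref{eq:parts} applies to the second sum. Hence
\[
|\nabla_bI_b(Z)|\le C\|\nabla Z\|_\infty\sum_{l=1,2}\delta^{N-l}\int_{K_l(b)\cap\mathcal N(Z)}|J| .
\]
By the Poincar\'e inequality on $[0,\delta]^N$ and the bound $|J|\le Ce$,
\begin{equation}\label{eq:avg}
\delta^{-N}\int_{[0,\delta]^N}\Big|I_b(Z)-\int J\wedge Z\Big|\,\dd b\le C\delta\,\|\nabla Z\|_\infty\int_{\mathcal N(Z)}e .
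\end{equation}

Fix a countable $C^1$-dense family $(Z_l)$ of compactly supported forms, and weights $w_l>0$ with $\sum_lw_l\|\nabla Z_l\|_\infty(2+\operatorname{diam}\spt Z_l)^N\le1$. We add \eqref{eq:avg} for $Z=Y_k$ and, with weight $w_l$, for all admissible integer translates of $Z_l$. The sum of the right-hand sides is at most $C\delta L=C/L$. So we can choose $b$ for which the same weighted sum of the errors $|I_b(Z)-\int J\wedge Z|$ is at most $C/L$, and for which
\begin{equation}\label{eq:skel}
\delta^{N-1}\int_{K_1(b)}e+\delta^{N-2}\int_{K_2(b)}e\le CL .
\end{equation}

\emph{Step 2: The cycle.}
By \eqref{eq:skel}, each edge has energy at most $CL^{2N-1}=o(1/\hat\eps)$. An edge on which $|u_k|\le\frac12$ somewhere has energy at least $c/\hat\eps$. Therefore $|u_k|>\frac12$ on $K_1(b)$. Let $d_f$ be the degree of $u_k$ on $\partial f$, and put $\Gamma=\sum_fd_f\,[f^*]$. The degrees on the faces of each $3$-cell add up to zero, so $\Gamma$ has no boundary in $B''/r_k$.

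We have $|d_f|\le C\int_{\partial f}|\nabla u_k|\le CL^N$. Thus \ref{G4} and \eqref{eq:skel} give $\M(\Gamma)=\delta^{N-2}\sum_f|d_f|\le C$.

On $K_1(b)$, the form $\alpha=j(u_k)-j(u_k/|u_k|)$ satisfies $|\alpha|\le C\sqrt{W(u_k)}\,|\nabla u_k|\le C\hat\eps e$. Moreover $\int_fJ=\pi d_f+\frac12\int_{\partial f}\alpha$. Summing by parts as in \eqref{eq:parts},
\[
|I_b(Z)-\pi\Gamma(Z)|\le C\hat\eps L\,\|\nabla Z\|_\infty .
\]
This proves i) for $\Gamma$, and ii) when tested on the forms $Z_l$. By the mass bound and \ref{G1}, the translates of $\Gamma$ and of $J/\pi$ have subsequential limits of finite mass. These agree on a dense family, which proves ii).

Finally we cut $\Gamma$ along a sphere lying between $B'/r_k$ and $B''/r_k$, chosen so that the slice has mass at most $Cr_k$. If $N=3$, the slice vanishes for large $k$. If $N\ge4$, it bounds by \ref{G2} a current of mass $O(r_k^{(N-2)/(N-3)})=o(r_k)$. Closing the inner part of $\Gamma$ with this current gives $\Gamma_k$. Neither i) nor ii) is affected.
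\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq} in regime \textup{(R)}]
Pass to a subsequence realizing the upper limit, and fix a large $R$.

\emph{Step 1: Cutting into cubes.}
Choose $t\in[0,R]$ such that the slices of $\Gamma_k$ by the hyperplanes $\{x_1\in t+R\Z\}$ have total mass at most $C/R$, and such that $\Gamma_k$ has mass at most $C/R$ in the $1$-neighborhood of these hyperplanes. If $N=3$ the slices vanish. If $N\ge4$, by \ref{G2} each slice bounds, within its hyperplane, a current of mass at most $C$ times its own. Closing the pieces with these currents writes $\Gamma_k$ as a sum of cycles, one in each closed slab.

We repeat this in the other coordinate directions, using the same hyperplanes for all the pieces. We obtain $\Gamma_k=\sum_Q\Gamma_Q$, where $Q$ runs over a grid of closed cubes of side $R$. Each $\Gamma_Q$ is an integral cycle supported in $Q$ and equal to $\Gamma_k$ in the interior of $Q$. If $\beta_Q$ is its mass in the $1$-neighborhood of $\partial Q$, then
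\begin{equation}\label{eq:walls}
\sum_Q\beta_Q\le C/R .
\end{equation}

\emph{Step 2: Estimating the pieces.}
Since $|\dd Y_k|\le C$, \ref{G2} gives $|\Gamma_Q(Y_k)|\le C\M(\Gamma_Q)^{\frac{N-1}{N-2}}$. So the cubes with $\M(\Gamma_Q)\le1/R$ contribute at most $CR^{-1/(N-2)}$ to $\Gamma_k(Y_k)$.

The number of remaining cubes that meet $\spt Y_k$ is bounded independently of $k$. Along a subsequence, call them $Q_k^1,\dots,Q_k^J$. We may assume that $r_kQ_k^j$ tends to a point $x^j$, that the normalized energy in $Q_k^j$ tends to $m_j$, and that $\beta_{Q_k^j}\to\beta_j$. We may also assume that, after integer translations, the cubes converge and $\Gamma_{Q_k^j}$ converges in the flat norm to a cycle $\Gamma^j$.

On $Q^j_k$, the metric and the form $\dd Y_k$ converge uniformly to the constant values of $g$ and $\iota_\xi\dd v_g$ at $x^j$. We measure masses with that constant metric. Then $\Gamma_{Q_k^j}(Y_k)$ converges to the flux $\Phi_j$ of the constant field $\xi(x^j)$ through any filling of $\Gamma^j$. By \ref{G2},
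\[
\Phi_j\le|\xi(x^j)|\,\Pi(\M(\Gamma^j)).
\]
In the interior of the limit cube, $\Gamma^j$ is the limit of the translated $J(u_k)/\pi$, by Lemma~\ref{lem:poly}, part ii). Hence \ref{G1} gives $\M(\Gamma^j)\le m_j+C\beta_j$. Using \eqref{eq:walls} and the local Lipschitz continuity of $\Pi$, we find
\begin{equation}\label{eq:cubes}
\limsup_{k\to\infty}P_k(u_k;\xi)\le\sum_j\Phi_j+CR^{-\frac1{N-2}}\le\sum_j|\xi(x^j)|\,m_jq(m_j)+CR^{-\frac1{N-2}} .
\end{equation}
For each $x$, the numbers $m_j$ with $x^j=x$ add up to at most $\mu(\{x\})$. So the last sum is at most the right-hand side of \eqref{eq:ineq}. We let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:profile} in regime \textup{(R)}]
Choose $B$ and $\xi$ as in the proof for regime (S). The left-hand side of \eqref{eq:cubes} is $p$, and $\sum_jm_j\le\E(p)$. By \eqref{eq:strict}, as $R\to\infty$ one index $j$ satisfies $m_j\to\E(p)$, $\M(\Gamma^j)\to\E(p)$ and $\Phi_j\to p$.

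The least filling mass of $\Gamma^j$ lies between $\Phi_j$ and $\Pi(\M(\Gamma^j))$, so it tends to $p$. By \ref{G3}, $\Gamma^j$ is at filling distance $o(1)$ from the boundary of a flat disk of volume $p$. The flux of $\nu$ through this disk tends to $p$, so its normal tends to $\nu$.

With the same translations, $J(u_k)/\pi$ converges along a subsequence to a cycle in $\R^N$ of mass at most $\E(p)$, by \ref{G1}. This cycle agrees with $\Gamma^j$ in the interior of the cube, where its mass is $\E(p)-o(1)$. Hence the two cycles differ by $o(1)$ in mass. We recenter at the center of the disk and take a diagonal sequence as $R\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABO} G.~Alberti, S.~Baldo and G.~Orlandi. Variational convergence for functionals of Ginzburg-Landau type. \emph{Indiana Univ. Math. J.}, 54:1411--1472, 2005.

\bibitem{Alm} F.~Almgren. Optimal isoperimetric inequalities. \emph{Indiana Univ. Math. J.}, 35:451--547, 1986.

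\bibitem{BP} T.~Bartsch and A.~Pistoia. Periodic vortex dipoles near closed geodesics on Riemannian surfaces. arXiv:2611.12743, 2026.

\bibitem{BGS} F.~B\'ethuel, P.~Gravejat and J.-C.~Saut. Travelling waves for the Gross-Pitaevskii equation II. \emph{Comm. Math. Phys.}, 285:567--651, 2009.

\bibitem{BOS} F.~Bethuel, G.~Orlandi and D.~Smets. Vortex rings for the Gross-Pitaevskii equation. \emph{J. Eur. Math. Soc.}, 6:17--94, 2004.

\bibitem{BK} S.~Boatto and J.~Koiller. Vortices on closed surfaces. In \emph{Geometry, Mechanics, and Dynamics}, pages 185--237. Springer, 2015.

\bibitem{BDF} V.~B\"ogelein, F.~Duzaar and N.~Fusco. A sharp quantitative isoperimetric inequality in higher codimension. \emph{Atti Accad. Naz. Lincei Rend. Lincei Mat. Appl.}, 26:309--362, 2015.

\bibitem{BJ} J.~C.~Bronski and R.~L.~Jerrard. Soliton dynamics in a potential. \emph{Math. Res. Lett.}, 7:329--342, 2000.

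\bibitem{BGT} N.~Burq, P.~G\'erard and N.~Tzvetkov. Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds. \emph{Amer. J. Math.}, 126:569--605, 2004.

\bibitem{Caz} T.~Cazenave. \emph{Semilinear Schr\"odinger Equations}. Courant Lecture Notes 10. Amer. Math. Soc., 2003.

\bibitem{CS} K.-S.~Chen and P.~Sternberg. Dynamics of Ginzburg-Landau and Gross-Pitaevskii vortices on manifolds. arXiv:1211.6780, 2012.

\bibitem{CM} D.~Chiron and M.~Mari\c s. Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity. \emph{Arch. Ration. Mech. Anal.}, 226:143--242, 2017.

\bibitem{CP} D.~Chiron and E.~Pacherie. A uniqueness result for the two-vortex traveling wave in the nonlinear Schr\"odinger equation. \emph{Anal. PDE}, 16, 2023.

\bibitem{CNOO} D.~Corona, S.~Nardulli, R.~Oliver-Bonafoux and G.~Orlandi. Multiplicity of solutions for Gross-Pitaevskii equations on Riemannian manifolds. arXiv:2511.21349, 2025.

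\bibitem{DJMW} M.~del~Pino, R.~Juneman, M.~Musso and J.~Wei. On the vortex filament conjecture for the Gross-Pitaevskii equation. arXiv:2609.13078, 2026.

\bibitem{FGJS} J.~Fr\"ohlich, S.~Gustafson, B.~L.~G.~Jonsson and I.~M.~Sigal. Solitary wave dynamics in an external potential. \emph{Comm. Math. Phys.}, 250:613--642, 2004.

\bibitem{GJ} R.~Geroch and P.~S.~Jang. Motion of a body in general relativity. \emph{J. Math. Phys.}, 16:65--67, 1975.

\bibitem{GLQW} C.~Gui, S.~Lai, G.~Qin and J.~Wei. Planar Gross-Pitaevskii traveling waves at every subsonic speed. arXiv:2609.08906, 2026.

\bibitem{Jer99} R.~L.~Jerrard. Lower bounds for generalized Ginzburg-Landau functionals. \emph{SIAM J. Math. Anal.}, 30:721--746, 1999.

\bibitem{Jer02} R.~L.~Jerrard. Vortex filament dynamics for Gross-Pitaevsky type equations. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 1:733--768, 2002.

\bibitem{JS} R.~L.~Jerrard and D.~Smets. On the motion of a curve by its binormal curvature. \emph{J. Eur. Math. Soc.}, 17:1487--1515, 2015.

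\bibitem{JR} C.~A.~Jones and P.~H.~Roberts. Motions in a Bose condensate IV: Axisymmetric solitary waves. \emph{J. Phys. A}, 15:2599--2619, 1982.

\bibitem{Kim} Y.~Kimura. Vortex motion on surfaces with constant curvature. \emph{Proc. R. Soc. Lond. A}, 455:245--259, 1999.

\bibitem{Maris} M.~Mari\c s. Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity. \emph{Ann. of Math. (2)}, 178:107--182, 2013.

\bibitem{San} E.~Sandier. Lower bounds for the energy of unit vector fields and applications. \emph{J. Funct. Anal.}, 152:379--403, 1998.

\bibitem{Simon} L.~Simon. \emph{Lectures on Geometric Measure Theory}. Australian National University, 1983.

\bibitem{Stu} D.~M.~A.~Stuart. The geodesic hypothesis and non-topological solitons on pseudo-Riemannian manifolds. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 37:312--362, 2004.

\end{thebibliography}

\end{document}
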